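\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{defi}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}^{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lf}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{C}}
\newcommand{\SL}{\mathrm{SL}(2,\C)}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[Instability of compact holomorphic foliations]{Instability of compact holomorphic foliations via actions of the Jacobi group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{MSC-class. Primary: 32M25, 37F75; Secondary: 32M05, 37C85, 57R30}

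\begin{document}

\begin{abstract}
We disprove the periodic orbit conjecture in the holomorphic category. We construct a compact complex manifold of dimension $10$ with a regular holomorphic foliation whose leaves are all biholomorphic to the Fermat cubic and have unbounded area. The non-stable leaves fill a hypersurface. Their holonomy groups are isomorphic to $\zz^{2}$, and their torsion loci are cut out by that hypersurface. As a consequence, the conjecture fails for every positive dimension of the leaves and every codimension greater than $8$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives a negative answer to the {\it periodic orbit conjecture} for holomorphic foliations of compact complex manifolds.

\begin{defi}
A regular foliation is {\it compact} if the ambient manifold and all the leaves are compact. A leaf is {\it stable} if it has arbitrarily small invariant neighborhoods.
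\end{defi}

The conjecture goes back to Reeb and Haefliger and asserts that every leaf of a compact foliation is stable. Equivalent formulations are that all holonomy groups are finite, or that the volume of the leaves is bounded \cite{Eps76}. It is true in real codimension at most $2$ \cite{EMS77,Vog76}. It is false for smooth and real analytic foliations, by examples of Sullivan, Thurston \cite{Sul76} and Epstein and Vogt \cite{EV78}.

In the holomorphic category, the known results for compact manifolds have all been positive. The conjecture holds in complex codimension one \cite{Kau78}, in K\"ahler manifolds \cite{EMS77,Per01}, for the orbits of a holomorphic vector field \cite{Hol77}, and for foliations by curves that admit a plurinegative taming form \cite{Iva11}. M\"uller found a non-stable holomorphic foliation with compact leaves, but its ambient manifold is not compact (cf.\ \cite{Hol80}).

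The closest work to ours is due to Rib\'on. Let $\Lf$ be a leaf of a compact holomorphic foliation $\F$. The {\it torsion locus} of its holonomy group is the largest invariant germ of analytic set on which every element of the group has finite order. Denote by $V_{\Lf}$ its saturation, a germ of analytic set along $\Lf$. The main theorem of \cite{Rib26a} states that $\dim V_{\Lf}>\dim \F$ and that the restriction of $\F$ to $V_{\Lf}$ has stable leaves. In codimension $2$, a compact invariant analytic set of codimension at most $1$ with the latter property is obtained in \cite{Rib26b}. The conjecture says that $V_{\Lf}$ is always a full neighborhood of $\Lf$, and both papers record it as open. Our main result settles it.

\begin{thm}
\label{thm:main}
There exist a connected compact complex manifold $M$ of dimension $10$, a regular holomorphic foliation by curves $\F$ of $M$ and a holomorphic first integral $t:M\to\pp$ with the following properties, where $D=t^{-1}(0)$ is a non-empty hypersurface.
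\begin{enumerate}
\item Every leaf of $\F$ is compact and biholomorphic to the Fermat cubic.
\item Given a Hermitian metric on $M$, there exists $c>1$ such that
\[ c^{-1}\,(1+|t(\Lf)|^{-4})\leq \mathrm{area}(\Lf)\leq c\,(1+|t(\Lf)|^{-4}) \]
for every leaf $\Lf\not\subset D$. In particular the area of the leaves is unbounded.
\item A leaf is stable if and only if it is not contained in $D$.
\end{enumerate}
\end{thm}

We also determine the holonomy of the non-stable leaves and the germs $V_{\Lf}$.

\begin{thm}
\label{thm:hol}
Let $\Lf\subset D$ be a leaf of the foliation in Theorem \ref{thm:main} and let $T$ be a transverse section at a point of $\Lf$. Then the holonomy representation of $\pi_{1}(\Lf)\simeq\zz^{2}$ is faithful, and the germ of fixed point set of every non-trivial holonomy map is $D\cap T$. In particular $V_{\Lf}=(D,\Lf)$.
\end{thm}

By taking products we see that the codimension of $V_{\Lf}$ can be any natural number.

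\begin{cor}
\label{cor:all}
Let $k\geq1$, $d\geq k$ and $q\geq 9k$. There exists a compact holomorphic foliation of dimension $d$ and codimension $q$ with a non-stable leaf $\Lf$ such that the holonomy group of $\Lf$ is isomorphic to $\zz^{2k}$ and $V_{\Lf}$ has codimension $k$. In particular, the holomorphic periodic orbit conjecture is false for all $d\geq1$ and $q\geq9$.
\end{cor}

Our methods do not decide the conjecture in codimensions $2\leq q\leq 8$.

\strut

The starting point is an idea of Thurston \cite{Sul76}. A closed plane curve of size $\rho$ encloses an area of order $\rho^{2}$. Hence, when it is lifted to a closed curve in the Heisenberg group, the central component of the velocity can be made to dominate the others. As $\rho\to\infty$, the tangent directions converge to the direction of the center, whose orbits in a nilmanifold are closed.

The obstacle to a holomorphic version is that a compact Riemann surface has no non-constant holomorphic map to $\C^{2}$. We use a meromorphic map $s:\K\to\C^{2}$, where $\K$ is an elliptic curve, and we absorb each pole by blowing up a point and contracting the corresponding asymptotic direction of $s$. The contractions belong to $\SL$. This leads to the Jacobi group $\J$, the semidirect product of $\SL$ and the complex Heisenberg group. The procedure works for a class of maps $s$ that are part of what we call {\it admissible pairs} (Definition \ref{def:adm}), and it yields the following statement.

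\begin{thm}
\label{thm:criterion}
Let $\K$ be an elliptic curve that has an admissible pair. Let $N$ be a connected compact complex manifold with a holomorphic action of $\J$ such that the center $\C$ of the Heisenberg group acts through a free action of an elliptic curve $E=\C/\Lambda$. Then there is a holomorphic fiber bundle $M$ with fiber $N$, over a blow-up of $\K\times\pp$ at finitely many points of $\K\times\{0\}$, with the following properties. Here $t:M\to\pp$ is the projection, $D=t^{-1}(0)$ and $\partial$ is a non-zero holomorphic vector field on $\K$.
\begin{enumerate}
\item $M\setminus D=\K\times(\pp\setminus\{0\})\times N$ as a bundle.
\item The action of $E$ on the last factor extends to a free action on $M$ that preserves every fiber of the bundle.
\item The vector field $t^{2}\partial$ extends to a holomorphic vector field $X$ on $M\setminus t^{-1}(\infty)$. Along $D$, it coincides with $-Z$, where $Z$ is the infinitesimal generator of the action of $\C/\Lambda$.
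\end{enumerate}
\end{thm}

Section \ref{sec:jacobi} provides a manifold $N$ of dimension $8$, by means of a classical arithmetic lattice. Section \ref{sec:admissible} provides an admissible pair on the Fermat cubic. Theorems \ref{thm:criterion} and \ref{thm:main} are proved in section \ref{sec:foliation}, and Theorem \ref{thm:hol} and Corollary \ref{cor:all} in section \ref{sec:holonomy}. The construction relies on one non-elementary result, the cocompactness theorem quoted in section \ref{sec:quotient}.

\section{The Jacobi group}
\label{sec:jacobi}

We fix the notation for the group $\J$ and then make it act on a compact complex manifold.

\subsection{Preliminaries}
Given column vectors $v,\tilde v\in\C^{2}$, we write $[v,\tilde v]=\det(v,\tilde v)$.

\begin{defi}
The {\it Jacobi group} $\J$ is the complex Lie group $\C^{2}\times\C\times\SL$ with the law
\[ (v,c,A)(\tilde v,\tilde c,\tilde A)=(v+A\tilde v,\ c+\tilde c+[v,A\tilde v],\ A\tilde A). \]
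Its subgroup $\{(0,c,I):c\in\C\}$ is central, and we identify it with $\C$.
\end{defi}

\begin{rem}
We have $(v,c,A)^{-1}=(-A^{-1}v,-c,A^{-1})$ and thus
\begin{equation}
\label{equ:quot}
(v,c,A)^{-1}(\tilde v,\tilde c,\tilde A)=\bigl(A^{-1}(\tilde v-v),\ \tilde c-c-[v,\tilde v],\ A^{-1}\tilde A\bigr).
\end{equation}
We identify the Lie algebra of $\J$ with $\C^{2}\times\C\times\mathfrak{sl}(2,\C)$. If $g=(v,c,A)$ is a holomorphic map to $\J$ and $\partial$ is a holomorphic vector field on its domain, then \eqref{equ:quot} gives
\begin{equation}
\label{equ:mc}
g^{-1}\partial g=\bigl(A^{-1}\partial v,\ \partial c-[v,\partial v],\ A^{-1}\partial A\bigr).
\end{equation}
\end{rem}

\subsection{A compact manifold with an action of $\J$}
\label{sec:quotient}
We need the following classical result, see \cite[Theorem 8.1.2]{MR03} or \cite[Chapter IV, Th\'eor\`eme 1.1]{Vig80}.

\begin{theorem*}
Let $\mathcal{O}$ be an order in a quaternion division algebra $\mathcal{B}$ over an imaginary quadratic field $\mathbb{K}\subset\C$, and identify $\mathcal{B}\otimes_{\mathbb{K}}\C$ with $M_{2}(\C)$. Then $\mathcal{O}^{1}=\{A\in\mathcal{O}:\det A=1\}$ is a discrete cocompact subgroup of $\SL$.
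\end{theorem*}

\begin{defi}
Let $\Lambda=\zz[e^{2\pi i/3}]$ and $\mathbb{K}=\mathbb{Q}(e^{2\pi i/3})$. Consider the matrices
\[ {\bf i}=\begin{pmatrix} i&0\\0&-i\end{pmatrix},\qquad {\bf j}=\begin{pmatrix}0&1\\7&0\end{pmatrix}, \]
which satisfy ${\bf i}^{2}=-I$, ${\bf j}^{2}=7I$ and ${\bf ij}=-{\bf ji}$. We define $\mathcal{O}$ and $\mathcal{B}$ as the spans of $I,{\bf i},{\bf j},{\bf ij}$ over $\Lambda$ and $\mathbb{K}$ respectively.
\end{defi}

The four matrices form a complex basis of $M_{2}(\C)$. So the order $\mathcal{O}$ is a cocompact lattice of the additive group $M_{2}(\C)$.

\begin{lemma}
\label{lem:division}
$\mathcal{B}$ is a division algebra. Hence $\mathcal{O}^{1}$ is discrete and cocompact in $\SL$.
\end{lemma}

\begin{proof}
We have
\[ \det(a_{0}I+a_{1}{\bf i}+a_{2}{\bf j}+a_{3}{\bf ij})=a_{0}^{2}+a_{1}^{2}-7(a_{2}^{2}+a_{3}^{2}). \]
Suppose that this form has a non-trivial zero over $\mathbb{K}$. The prime $7$ splits in $\Lambda$. Let $\mathfrak{p}$ be a prime above it, so that $\Lambda/\mathfrak{p}=\mathbb{F}_{7}$ and $7\notin\mathfrak{p}^{2}$. Since $\Lambda$ is principal, we can assume that the $a_{j}$ belong to $\Lambda$ but not all of them to $\mathfrak{p}$. As $-1$ is not a square in $\mathbb{F}_{7}$, we get $a_{0},a_{1}\in\mathfrak{p}$. Then $7(a_{2}^{2}+a_{3}^{2})\in\mathfrak{p}^{2}$, and the same argument gives $a_{2},a_{3}\in\mathfrak{p}$, a contradiction.
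\end{proof}

\begin{pro}
\label{pro:N}
There exists a connected compact complex manifold $N$ of dimension $8$ with a holomorphic action of $\J$ such that the central subgroup $\C$ acts through a free action of $\C/\Lambda$.
\end{pro}

\begin{proof}
Given matrices $B=(v,w)$ and $\tilde B=(\tilde v,\tilde w)$, written by columns, we define
\[ \omega(B,\tilde B)=[v,\tilde v]-7[w,\tilde w]=\tr\bigl(\mathrm{adj}(B)\,\tilde B\,{\bf j}\bigr), \]
where $\mathrm{adj}(B)$ is the adjugate matrix. The first expression shows that $\omega$ is skew-symmetric and invariant under left multiplication by $\SL$. The second one shows that $\omega(\mathcal{O},\mathcal{O})\subset\Lambda$, because the ring $\mathcal{O}$ is preserved by $\mathrm{adj}$ and its elements have trace in $\Lambda$.

Let $G$ be the complex Lie group $M_{2}(\C)\times\C\times\SL$ with the law
\[ (B,c,A)(\tilde B,\tilde c,\tilde A)=(B+A\tilde B,\ c+\tilde c+\omega(B,A\tilde B),\ A\tilde A). \]
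It is connected and has dimension $8$. It contains $\J$ as the subgroup where the second column of $B$ vanishes. The set $\Gamma=\mathcal{O}\times\Lambda\times\mathcal{O}^{1}$ is a discrete subgroup of $G$. We define $N=G/\Gamma$, with $\J$ acting on the left.

Choose compact sets $K_{1},K_{2},K_{3}$ that project onto $\SL/\mathcal{O}^{1}$, $M_{2}(\C)/\mathcal{O}$ and $\C/\Lambda$ respectively (Lemma \ref{lem:division}). Let $(B,c,A)\in G$. Multiplying on the right by an element of $\{0\}\times\{0\}\times\mathcal{O}^{1}$, we achieve $A\in K_{1}$. Then an element of $\mathcal{O}\times\{0\}\times\{I\}$ achieves $B\in AK_{2}$, and an element of $\{0\}\times\Lambda\times\{I\}$ achieves $c\in K_{3}$. Thus $N$ is compact.

Finally, $(0,c,I)$ is central in $G$. So it fixes a point $g\Gamma$ if and only if it belongs to $\Gamma$, that is, if and only if $c\in\Lambda$.
\end{proof}

\section{Admissible pairs}
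\label{sec:admissible}

Here we introduce the holomorphic substitute for the plane curves of Thurston's example and show that it exists.

\begin{defi}
\label{def:adm}
Let $\K$ be an elliptic curve. An {\it admissible pair} $(s,h)$ on $\K$ consists of a meromorphic map $s$ from $\K$ to $\C^{2}$ and a meromorphic function $h$ on $\K$ such that
\begin{itemize}
\item[(A1)] $\theta=dh-[s,ds]$ is a non-zero holomorphic $1$-form on $\K$;
\item[(A2)] for every pole $p$ of $s$ there is a basis $e_{+},e_{-}$ of $\C^{2}$, with $[e_{+},e_{-}]=1$, such that $s=ae_{+}+be_{-}$, where $a$ has a simple pole at $p$, $b$ is holomorphic at $p$ and $db$ vanishes at $p$ to order at least $2$.
\end{itemize}
\end{defi}

\begin{rem}
The form $\theta$ has no zeros, and every pole of $h$ is a pole of $s$. The basis in (A2) may depend on $p$.
\end{rem}

\begin{pro}
\label{pro:adm}
The Fermat cubic has an admissible pair.
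\end{pro}

\begin{proof}
Let $\K$ be the projective closure of $\{u^{3}+w^{3}=2\}$ and put $z=u^{3}-1=1-w^{3}$. Then $(uw)^{3}=1-z^{2}$, and
\[ \theta_{0}=\frac{dz}{(uw)^{2}}=\frac{3\,du}{w^{2}} \]
is a nowhere vanishing holomorphic form on $\K$. In particular $z$ is a local coordinate wherever $z\notin\{1,-1,\infty\}$. In this proof, primes denote derivatives with respect to $z$.

We fix the positive real numbers
\[ r=\sqrt{97},\qquad \kappa=\frac{5+r}{12},\qquad \eta=\frac{4+r}{9},\qquad \ell=\kappa^{2}+3\kappa=\frac{151+23r}{72}. \]
They satisfy
\begin{align}
\ell\eta^{2}+(3\kappa^{2}-12\kappa-7)\,\eta+(3+9\kappa)&=0, \label{equ:id1}\\
3\ell\eta^{2}+(15-23\kappa^{2})\,\eta+(5-9\kappa)&=0. \label{equ:id2}
\end{align}
Indeed, after multiplication by $72$, the left hand sides are, term by term,
\begin{gather*}
(431+47r)+(-917-101r)+(486+54r),\\
(1293+141r)+(-1383-87r)+(90-54r).
\end{gather*}
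We define
\[ P=u(1+\kappa z),\qquad Q=w(1-\kappa z),\qquad R=z^{2}-\eta,\qquad s=\Bigl(\frac{P}{R},\frac{Q}{R}\Bigr). \]
At the three points at infinity, $u$ and $w$ have simple poles and $z$ has a triple pole, so $s$ is holomorphic there. Since $\eta\notin\{0,1\}$, the zeros of $R$ are simple and $uw$ does not vanish at them. Moreover, $1+\kappa z$ and $1-\kappa z$ have no common zero. Hence the poles of $s$ are exactly the zeros of $R$, and they are simple.

From $u^{3}=1+z$ we obtain
\begin{gather*}
P'=\frac{u(1+3\kappa+4\kappa z)}{3(1+z)},\qquad
P''=\frac{2u(-1+3\kappa+2\kappa z)}{9(1+z)^{2}},\\
P'''=\frac{2u(5-9\kappa-4\kappa z)}{27(1+z)^{3}}.
\end{gather*}
The derivative $Q^{(j)}$ is obtained from $P^{(j)}$ by replacing $(u,z)$ with $(w,-z)$ and multiplying by $(-1)^{j}$. Therefore the functions $W_{j}=QP^{(j)}-PQ^{(j)}$ are
\begin{align*}
W_{1}&=\frac{2uw}{3(1-z^{2})}\,\bigl(1+3\kappa-\ell z^{2}\bigr),\\
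W_{2}&=\frac{-4z\,uw}{9(1-z^{2})^{2}}\,\bigl(3\kappa^{2}+3\kappa-2-\ell z^{2}\bigr),\\
W_{3}&=\frac{4uw}{27(1-z^{2})^{3}}\,\bigl(3\ell z^{4}+(15-23\kappa^{2})z^{2}+5-9\kappa\bigr).
\end{align*}
The first two formulas give
\[ W_{1}-zW_{2}=\frac{2uw}{9(1-z^{2})^{2}}\,\bigl(\ell z^{4}+(3\kappa^{2}-12\kappa-7)z^{2}+3+9\kappa\bigr). \]
By \eqref{equ:id1} and \eqref{equ:id2}, both $W_{1}-zW_{2}$ and $W_{3}$ vanish at every zero of $R$.

Let us check (A2). Let $p$ be a zero of $R$, put $e_{+}=(P(p),Q(p))$ and choose $e_{-}$ with $[e_{+},e_{-}]=1$. Then $s=ae_{+}+be_{-}$ with
\[ b=[e_{+},s]=\frac{\varphi}{R},\qquad \varphi=P(p)\,Q-Q(p)\,P. \]
We have $\varphi(p)=0$ and $\varphi^{(j)}(p)=-W_{j}(p)$ for $j\geq 1$. Thus the function $\varphi+W_{2}(p)R/2$ vanishes at $p$, and its first three derivatives at $p$ are
\[ -W_{1}(p)+z(p)W_{2}(p)=0,\qquad -W_{2}(p)+W_{2}(p)=0,\qquad -W_{3}(p)=0. \]
It follows that $b=-W_{2}(p)/2+O\bigl((z-z(p))^{3}\bigr)$. Since $s$ has a simple pole at $p$, so does $a$. This proves (A2).

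Let us check (A1). On the one hand,
\[ [s,ds]=-\frac{W_{1}}{R^{2}}\,dz=\frac{2}{3}\cdot\frac{\ell z^{2}-(1+3\kappa)}{R^{2}}\,\theta_{0}. \]
On the other hand, the function $h_{0}=z\,uw/R$ satisfies
\[ 3\,dh_{0}=\frac{z^{4}+(5\eta-3)z^{2}-3\eta}{R^{2}}\,\theta_{0},\qquad
3\,dh_{0}-\theta_{0}=\frac{(7\eta-3)z^{2}-(\eta^{2}+3\eta)}{R^{2}}\,\theta_{0}. \]
Equation \eqref{equ:id1} can be rewritten as $\ell(\eta^{2}+3\eta)=(1+3\kappa)(7\eta-3)$. So, setting $\mu=(1+3\kappa)/(\eta^{2}+3\eta)>0$, we obtain
\[ [s,ds]=\frac{2\mu}{3}\,(3\,dh_{0}-\theta_{0}). \]
Then $h=2\mu h_{0}$ satisfies $dh-[s,ds]=2\mu\theta_{0}/3$, which proves (A1).
\end{proof}

\section{Compact foliations by elliptic curves}
\label{sec:foliation}

This section contains the proofs of Theorems \ref{thm:criterion} and \ref{thm:main}. Let $\K$ and $N$ be as in Theorem \ref{thm:criterion} and let $(s,h)$ be an admissible pair on $\K$. We denote by $\Sigma$ the set of poles of $s$ and by $\partial$ the vector field on $\K$ with $\theta(\partial)=1$. From now on, primes denote derivatives with respect to $\partial$. Thus (A1) reads
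\begin{equation}
\label{equ:one}
h'-[s,s']=1.
\end{equation}

We choose pairwise disjoint small discs $\Delta_{p}\ni p$ for $p\in\Sigma$, each with the coordinate $x$ such that $dx=\theta$ and $x(p)=0$. Let $A_{p}\in\SL$ be the matrix whose columns are the vectors $e_{+},e_{-}$ given by (A2) at $p$. In $\Delta_{p}$ we write $s=ae_{+}+be_{-}$, omitting the index $p$.

\begin{lemma}
\label{lem:local}
The functions $\alpha=xa$, $x^{2}a'$, $\beta=b'/x^{2}$ and $h+ab$ are holomorphic in $\Delta_{p}$. Moreover $(h+ab)'=1+2x\alpha\beta$.
\end{lemma}

\begin{proof}
The first three functions are holomorphic by (A2). Since $[s,s']=ab'-a'b$, Equation \eqref{equ:one} gives $(h+ab)'=1+2ab'=1+2x\alpha\beta$. A meromorphic function with holomorphic derivative is holomorphic.
\end{proof}

\subsection{The ambient manifold}
Let $S$ be the blow-up of $\K\times\pp$ at the points $(p,0)$ with $p\in\Sigma$. We denote by $t:S\to\pp$ the projection and put $S_{0}=t^{-1}(0)$, so that $S\setminus S_{0}=\K\times(\pp\setminus\{0\})$. The surface $S$ is covered by
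\[ U_{\infty}=S\setminus S_{0},\qquad U_{0}=(\K\setminus\Sigma)\times\C \]
and, for each $p\in\Sigma$, the two standard charts of the blow-up of $\Delta_{p}\times\C$:
\begin{align*}
U_{p,1}&=\{(x,y)\in\Delta_{p}\times\C\}, & t&=xy,\\
U_{p,2}&=\{(\xi,t)\in\C^{2}:\xi t\in\Delta_{p}\}, & x&=\xi t.
\end{align*}
In $U_{p,1}\cap U_{p,2}$ the function $\xi=x/t=1/y$ is holomorphic and has no zeros.

\begin{defi}
For each of these open sets $U_{j}$ we define a map $g_{j}:U_{j}\setminus S_{0}\to\J$ by
\begin{align*}
g_{\infty}&=(0,\ 0,\ I),\\
g_{0}&=\bigl(s/t,\ h/t^{2},\ I\bigr),\\
g_{p,1}&=\bigl(s/t,\ h/t^{2},\ A_{p}\diag(x^{-2},x^{2})\bigr),\\
g_{p,2}&=\bigl(be_{-}/t,\ (h+ab)/t^{2},\ A_{p}\diag(t^{-2},t^{2})\bigr).
\end{align*}
\end{defi}

These maps are holomorphic. For $g_{p,1}$ this is because $x\neq0$ in $U_{p,1}\setminus S_{0}$, and for $g_{p,2}$ it follows from Lemma \ref{lem:local}.

\begin{lemma}
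\label{lem:cocycle}
Every map $g_{j}^{-1}g_{k}$ extends to a holomorphic map $U_{j}\cap U_{k}\to\J$.
\end{lemma}

\begin{proof}
The only intersections of two distinct charts that meet $S_{0}$ are $U_{0}\cap U_{p,1}$ and $U_{p,1}\cap U_{p,2}$. Note that $U_{0}\cap U_{p,2}$ does not, since $\xi t=x\neq0$ there.

In $U_{0}\cap U_{p,1}$ we have $x\neq0$, and \eqref{equ:quot} gives
\[ g_{0}^{-1}g_{p,1}=\bigl(0,\ 0,\ A_{p}\diag(x^{-2},x^{2})\bigr). \]
In $U_{p,1}\cap U_{p,2}$ we use \eqref{equ:quot}, $be_{-}-s=-ae_{+}$ and $[s,be_{-}]=ab$ to get
\[ g_{p,1}^{-1}g_{p,2}=\bigl((-x^{2}a/t,\,0),\ 0,\ \diag(x^{2}/t^{2},t^{2}/x^{2})\bigr)
=\bigl((-\xi\alpha,\,0),\ 0,\ \diag(\xi^{2},\xi^{-2})\bigr). \]
Both expressions are holomorphic maps to $\J$ on the whole intersection.
\end{proof}

By continuity, the extended maps satisfy the cocycle relations.

\begin{defi}
\label{def:M}
Let $M\to S$ be the holomorphic fiber bundle obtained from the sets $U_{j}\times N$ by identifying $(\sigma,n)\in U_{k}\times N$ with $(\sigma,(g_{j}^{-1}g_{k})(\sigma)\cdot n)\in U_{j}\times N$, for $\sigma\in U_{j}\cap U_{k}$.
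\end{defi}

The complex manifold $M$ is compact and connected, since $S$ and $N$ are, and it has dimension $\dim N+2$. We also denote by $t$ the composition $M\to S\to\pp$ and put $D=t^{-1}(0)$.

\subsection{The foliation}
The chart $U_{\infty}\times N$ identifies $M\setminus D$ with $\K\times(\pp\setminus\{0\})\times N$. We regard $\partial$ as a vector field on this product, tangent to the first factor, and study its behavior along $D$.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Property (1) holds by construction. The central subgroup $\C$ of $\J$ commutes with the transition maps. So its actions on the sets $U_{j}\times N$ glue together, and this proves (2).

Given $\zeta$ in the Lie algebra of $\J$, let $\zeta^{\sharp}$ be the vector field on $N$ with flow $(\tau,n)\mapsto\exp(\tau\zeta)\cdot n$. It depends linearly on $\zeta$, and $Z=(0,1,0)^{\sharp}$ in every chart. The point $(\sigma,n)$ of $U_{\infty}\times N$ corresponds to the point $(\sigma,g_{j}(\sigma)^{-1}\cdot n)$ of $U_{j}\times N$. Hence, in the chart $U_{j}\times N$ and outside $D$, the vector field $X=t^{2}\partial$ has the expression
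\begin{equation}
\label{equ:X}
X=t^{2}\partial_{S}-\bigl(t^{2}g_{j}^{-1}\partial_{S}\,g_{j}\bigr)^{\sharp},
\end{equation}
where $\partial_{S}$ is the vector field induced by $\partial$ on $S\setminus S_{0}$. Note that $\partial_{S}t=0$. We compute both terms by means of \eqref{equ:mc}, \eqref{equ:one} and Lemma \ref{lem:local}.

In $U_{0}$ the vector field $\partial_{S}=\partial$ is holomorphic and
\[ t^{2}g_{0}^{-1}\partial_{S}\,g_{0}=(ts',\ 1,\ 0). \]

In $U_{p,1}$ we have $\partial_{S}=\partial_{x}-(y/x)\partial_{y}$ and $t/x=y$. Thus
\begin{align*}
t^{2}\partial_{S}&=ty\,(x\partial_{x}-y\partial_{y}),\\
t^{2}g_{p,1}^{-1}\partial_{S}\,g_{p,1}&=\bigl((t\,x^{2}a',\ t\beta),\ 1,\ \diag(-2ty,2ty)\bigr).
\end{align*}

In $U_{p,2}$ we have $\partial_{S}=t^{-1}\partial_{\xi}$, $x=\xi t$ and $b'=\xi^{2}t^{2}\beta$. Thus
\begin{align*}
t^{2}\partial_{S}&=t\,\partial_{\xi},\\
t^{2}g_{p,2}^{-1}\partial_{S}\,g_{p,2}&=\bigl((0,\,b'/t),\ (h+ab)',\ 0\bigr)=\bigl((0,\,t\xi^{2}\beta),\ 1+2t\xi\alpha\beta,\ 0\bigr).
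\end{align*}

In the three cases, \eqref{equ:X} takes the form $X=-Z+tY_{j}$, where $Y_{j}$ is a holomorphic vector field on the whole of $U_{j}\times N$. These charts cover $D$, so (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:criterion} to the manifold $N$ of Proposition \ref{pro:N} and the Fermat cubic $\K$ (Proposition \ref{pro:adm}). Then $\dim M=10$. The curve $E=\C/\zz[e^{2\pi i/3}]$ is biholomorphic to $\K$, since both have $j$-invariant $0$.

The vector field $X$ has no zeros in $M\setminus t^{-1}(\infty)$. Indeed, it equals $t^{2}\partial$ outside $D$, and it equals $-Z$ along $D$, where $E$ acts freely. The vector field $\partial$ has no zeros in $M\setminus D$. The two are proportional on the common domain, so they define a regular holomorphic foliation by curves $\F$ of $M$, with first integral $t$. The leaves outside $D$ are the curves $\K\times\{(\tau,n)\}$. The leaves in $D$ are the orbits of the free action of $E$. This proves (1).

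Fix a Hermitian metric on $M$ and let $\nu=\frac{i}{2}\theta\wedge\overline{\theta}$. The area of a leaf $\Lf=\K\times\{(\tau,n)\}$ is $\int_{\Lf}\|\partial\|^{2}\nu$, and it equals $|\tau|^{-4}\int_{\Lf}\|X\|^{2}\nu$ if $\tau\neq\infty$. The function $\|X\|$ is bounded above and below by positive constants on the compact set $\{|t|\leq1\}$, and so is $\|\partial\|$ on the compact set $\{|t|\geq1\}$. This proves (2).

The leaves outside $D$ are stable because $\F$ is a product foliation in $M\setminus D$. Let $\varpi:M\to S\to\K$ be the projection. It is constant on each leaf contained in $D$ and surjective on each of the other leaves. Given a leaf $\Lf\subset D$, consider a small disc $\Delta\subset\K$ around the point $\varpi(\Lf)$. Every leaf contained in the neighborhood $\varpi^{-1}(\Delta)$ of $\Lf$ lies in $D$. Since $D$ has empty interior, $\varpi^{-1}(\Delta)$ contains no invariant neighborhood of $\Lf$. This proves (3).
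\end{proof}

\begin{rem}
The vector field $\partial$ is a meromorphic section of the tangent bundle $T\F$ with divisor $-2\,t^{*}(0)$. Hence $T\F\simeq t^{*}\mathcal{O}_{\pp}(-2)$, and $\F$ is not generated by a global holomorphic vector field, in agreement with Holmann's theorem \cite{Hol77}. The manifold $M$ is not K\"ahler, by \cite{EMS77}.
\end{rem}

\section{Holonomy groups and torsion loci}
\label{sec:holonomy}

It remains to describe the holonomy along $D$. The argument compares the periods of $X$ on $D$, which are constant, with its periods outside $D$, which grow like $|t|^{-2}$.

\begin{proof}[Proof of Theorem \ref{thm:hol}]
The vector field $X$ is complete, since it is tangent to the compact level sets of $t$. Let $\Phi_{\tau}$, $\tau\in\C$, be its flow. Let $m_{0}\in\Lf$ be the base point of $T$. The map $\tau\mapsto\Phi_{\tau}(m_{0})$ identifies $\Lf$ with $\C/\Lambda$ and $\pi_{1}(\Lf,m_{0})$ with $\Lambda$. The holonomy map of $\lambda\in\Lambda$ is
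\[ \phi_{\lambda}(m)=\Phi_{\rho_{\lambda}(m)}(m), \]
where $\rho_{\lambda}$ is the germ of holomorphic function on $(T,m_{0})$ determined, via the implicit function theorem, by $\rho_{\lambda}(m_{0})=\lambda$ and $\Phi_{\rho_{\lambda}(m)}(m)\in T$.

Since $\Phi_{\lambda}$ is the identity on $D$, we have $\rho_{\lambda}=\lambda$ and $\phi_{\lambda}=\mathrm{id}$ on $D\cap T$. Now suppose that $\lambda\neq0$ and that $\phi_{\lambda}$ fixes a point $m\in T\setminus D$. On the leaf through $m$ we have $X=t(m)^{2}\partial$. Therefore $t(m)^{2}\rho_{\lambda}(m)$ belongs to the lattice of periods of $\theta$. This is impossible for $m$ close to $m_{0}$, because that number is then non-zero and arbitrarily small. We deduce
\begin{equation}
\label{equ:fix}
\fix(\phi_{\lambda})=(D\cap T,m_{0})\qquad\text{for every }\lambda\in\Lambda\setminus\{0\}.
\end{equation}
The transverse section $T$ is not contained in the invariant hypersurface $D$. So \eqref{equ:fix} implies that the holonomy representation is faithful.

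The holonomy group acts trivially on $D\cap T$, and thus $D\cap T$ is contained in the torsion locus. Conversely, $\phi_{1}$ has some finite order $n$ on the torsion locus. Hence the torsion locus is contained in $\fix(\phi_{n})=D\cap T$. By saturating, we obtain $V_{\Lf}=(D,\Lf)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $M'=M^{k}\times\K^{d-k}\times\K^{q-9k}$, foliated by the sets
\[ \Lf_{1}\times\dots\times\Lf_{k}\times\K^{d-k}\times\{\mathrm{point}\}, \]
where $\Lf_{1},\dots,\Lf_{k}$ are leaves of $\F$. This is a compact holomorphic foliation of dimension $d$ and codimension $q$. Let $\Lf$ be a leaf such that all the $\Lf_{j}$ lie in $D$. It is not stable, since otherwise the projections of its invariant neighborhoods to the first factor would show that $\Lf_{1}$ is stable.

The holonomy group of $\Lf$ is the product of the holonomy groups of the $\Lf_{j}$. It acts on a transverse section $T_{1}\times\dots\times T_{k}\times T'$ factor by factor, and trivially on $T'$. By Theorem \ref{thm:hol}, it is isomorphic to $\zz^{2k}$ and it acts trivially on
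\[ (D\cap T_{1})\times\dots\times(D\cap T_{k})\times T'. \]
By \eqref{equ:fix}, this set is also the fixed point set of every positive power of $(\phi_{1},\dots,\phi_{1},\mathrm{id})$. Hence it is the torsion locus, and $V_{\Lf}$ has codimension $k$. The last assertion of the corollary is the case $k=1$.
\end{proof}

\end{document}
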